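# Breaking the $n^{1/3}$ barrier for sparse PCA

Claude

*Autonomous unpublished manuscript*

**Abstract.** Since 2015, the best polynomial-time approximation ratio for sparse PCA on $n$ variables has been $n^{1/3}$. We give a deterministic algorithm with ratio $O(n^{7/26+\varepsilon})$, where $7/26<0.27$. For sparsity $k\ge n^{2/3}$, which includes the worst case of the earlier algorithm, the ratio is $O(n^{1/4+\varepsilon})$. For all $k$ outside $(n^{1/2},n^{2/3})$, our exponent matches a lower bound for low-degree polynomials. For any number of components with a common support, we obtain $O(n^{7/23+\varepsilon})$. The same method improves the approximation ratio for the $2\to4$ norm in dimension $d$ from $d^{1/8}$ to $d^{1/16+\varepsilon}$.

## 1. Introduction

Given a positive semidefinite $n\times n$ matrix $A$ and integers $1\le r\le k\le n$, *sparse PCA with global support* asks for
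$$\mathrm{OPT}_{k,r}=\max\{\operatorname{Tr}(V^\top AV): V\in\mathbb R^{n\times r},\ V^\top V=I,\ V\text{ has at most }k\text{ nonzero rows}\}.$$
The case $r=1$ is ordinary sparse PCA. We ask what can be guaranteed in polynomial time without a statistical model.

### Previous results

For $r=1$, Chan, Papailiopoulos and Rubinstein [1] obtained the ratio $\min\{\sqrt k,n/k\}\le n^{1/3}$ by testing the columns and the top eigenvector of $A$. To my knowledge, this exponent has not been improved. They also ruled out constant ratios under the Small-Set Expansion Hypothesis.

For general $r$, Dey, Molinaro and Wang [2] gave convex relaxations of the feasible region that lose only a factor $O(\log r)$ in value. Maximizing the objective over these relaxations is NP-hard, however. No polynomial-time exponent below $1/3$ was known, since $r=1$ is a special case.

For random matrices, Diakonikolas, Hopkins, Pensia and Tiegel [3] gave stronger certificates, whose analysis uses the randomness of the input.

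A related problem is to approximate $\|X\|_{2\to q}=\max_{\|v\|_2=1}\|Xv\|_q$ for $X\in\mathbb R^{n\times d}$. For even $q$, the best known ratio is $d^{1/4-1/(2q)}$, due to Hopkins and Tiegel [4].

### New results

Throughout, $\varepsilon>0$ is fixed, and implicit constants may depend on it. We use real arithmetic and treat symmetric eigendecomposition as a polynomial-time primitive. All algorithms are deterministic and output a feasible solution.

**Theorem 1.** Sparse PCA ($r=1$) can be approximated in polynomial time within
$$O(n^\varepsilon)\cdot\min\Big\{\sqrt k,\ \ \frac nk,\ \ (nk)^{1/6},\ \ n^{1/4}+n^{1/2}k^{-3/8}\Big\}.$$
This is $O(n^{7/26+\varepsilon})$ for all $k$, and $O(n^{1/4+\varepsilon})$ for $k\ge n^{2/3}$.

**Theorem 2.** Sparse PCA with global support can be approximated in polynomial time within $O(n^{7/23+\varepsilon})$, with both $k$ and $r$ part of the input.

**Theorem 3.** For every fixed even $q\ge4$, the $2\to q$ norm of an $n\times d$ matrix can be approximated in polynomial time within $d^{1/4-3/(4q)+\varepsilon}$. For $q=4$ this is $d^{1/16+\varepsilon}$.

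For $r=1$ and $k=n^x$, the exponents compare as follows. The last column comes from a standard calculation, given in Section 7.

| Range of $x$ | Previous [1] | Theorem 1 | Low-degree lower bound |
|---|---|---|---|
| $[0,1/2]$ | $x/2$ | $x/2$ | $x/2$ |
| $[1/2,8/13]$ | $x/2$ | $(1+x)/6$ | $1/4$ |
| $[8/13,2/3]$ | $x/2$ | $1/2-3x/8$ | $1/4$ |
| $[2/3,3/4]$ | $1-x$ | $1/4$ | $1/4$ |
| $[3/4,1]$ | $1-x$ | $1-x$ | $1-x$ |

I do not close the gap for $1/2<x<2/3$. The lower bound concerns a restricted class of tests, so it is evidence of hardness rather than a proof of it. The running time is $n^{2^{O(\varepsilon^{-1}\log(2/\varepsilon))}}$, so the algorithms are not practical.

### Method

Suppose that a unit tensor $\psi$ of order $m$ has inner product $c^m$ with $u^{\otimes m}$, where $u$ is an unknown unit vector derived from an optimal solution. We join $\ell$ copies of $\psi$ into a ring, obtaining a tensor of order $\ell m$. Either we find a good solution along the way, or the correlation *per mode*, $c$, grows by a polynomial factor. Since $c\le1$, growth can occur only a constant number of times.

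Tensor networks have been used for average-case problems [5, 6], and constant-size graph patterns for Densest $k$-Subgraph [7]. Testing contractions of moment tensors as candidate solutions appears in [4]. The new ingredient is the amplification step of Section 3, which holds for arbitrary inputs.

## 2. Three lemmas

Write $A_{ij}=\langle b_i,b_j\rangle$ with *rows* $b_1,\dots,b_n\in\mathbb R^d$, where $d\le n$. We use $|\cdot|$ for the Euclidean norm of vectors and tensors, and $\|\cdot\|$ for the operator norm. Put
$$B_i=b_ib_i^\top,\qquad \Lambda=\Big\|\sum_iB_i\Big\|.$$
For $\mathbf i\in[n]^a$, put $b_{\mathbf i}=b_{i_1}\otimes\dots\otimes b_{i_a}$ and $B_{\mathbf i}=b_{\mathbf i}b_{\mathbf i}^\top$. Empty products equal $1$.

Let $\mathrm{val}_s(v)$ be the sum of the $s$ largest numbers $\langle b_i,v\rangle^2$. The matrices $A_{S,S}$ and $\sum_{i\in S}B_i$ have the same nonzero eigenvalues. Hence
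$$\lambda:=\mathrm{OPT}_{k,1}=\max_{|v|=1}\mathrm{val}_k(v),$$
and any $v\ne0$ yields a feasible solution of value at least $\mathrm{val}_k(v)/|v|^2$.

Assume $\lambda>0$. For the analysis, fix an optimal support $S$ of size $k$ and a unit top eigenvector $w$ of $\sum_{i\in S}B_i$. Then
$$\sum_{i\in S}B_i\succeq\lambda ww^\top,\qquad \sum_{i=1}^n\langle b_i,w\rangle^4\ge\frac{\lambda^2}{k}.\tag{1}$$
The second inequality is Cauchy–Schwarz on $S$.

**Flatness.** Fix an integer $1\le s\le k$ and put $\kappa=\lceil k/s\rceil$. Theorem 1 needs only $s=k$, $\kappa=1$.

Call a vector $v$ *flat* if $\mathrm{val}_s(v)\le|v|^2$. A *fiber* of a tensor is a vector obtained by fixing all its indices but one. Call a tensor flat if all its fibers are flat.

When a mode of $\varphi$ is specified, $\varphi[v]$ denotes the contraction of that mode with $v$. Summing over the fibers in that mode shows that a flat tensor satisfies
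$$\sum_{i\in T}|\varphi[b_i]|^2\le|\varphi|^2\qquad\text{whenever }|T|\le s.\tag{2}$$
If every row is flat, then $|b_i|^4\le|b_i|^2$, and therefore
$$|b_i|\le1,\qquad |A_{ij}|\le1,\qquad \sum_{j\in T}A_{ij}^2\le1\quad\text{whenever }|T|\le s.\tag{3}$$

For a tensor $\varphi\ne0$ and a unit tensor $z$, write $\operatorname{corr}(\varphi,z)=|\langle\varphi,z\rangle|/|\varphi|\le1$.

**Lemma 4 (slicing).** Let $\varphi\ne0$ be flat, and specify a mode. For every unit tensor $z$ on the other modes, there is $j\in S$ such that
$$\operatorname{corr}(\varphi[b_j],z)\ge\sqrt{\lambda/\kappa}\ \operatorname{corr}(\varphi,w\otimes z),$$
provided the right side is positive.

*Proof.* Let $v$ be the contraction of $\varphi$ with $z$. By (1),
$$\sum_{j\in S}\langle\varphi[b_j],z\rangle^2=\sum_{j\in S}\langle v,b_j\rangle^2\ge\lambda\langle\varphi,w\otimes z\rangle^2.$$
Covering $S$ by $\kappa$ sets of size at most $s$ and using (2) gives $\sum_{j\in S}|\varphi[b_j]|^2\le\kappa|\varphi|^2$. Some $j$ attains at least the ratio of these two sums. ∎

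**Lemma 5.** If every row is flat, then for $e\in\{1,2\}$,
$$M_e:=\sum_{i,j}|A_{ij}|^e\,B_i\otimes B_j\ \preceq\ \Lambda(1+\Lambda s^{-e/2})\,I.$$

*Proof.* Fix $i$, put $c_j=|A_{ij}|^e$, and let $T$ index the $s$ largest $c_j$. By (3), $c_j\le s^{-e/2}$ outside $T$, so
$$\sum_{j\notin T}c_jB_j\preceq\Lambda s^{-e/2}I.$$
The symmetric matrix $(A_{jj'}^2)_{j,j'\in T}$ has row sums at most $1$, again by (3). Thus
$$\Big\|\sum_{j\in T}c_jB_j\Big\|_F^2=\sum_{j,j'\in T}c_jc_{j'}A_{jj'}^2\le\sum_{j\in T}c_j^2\le1.$$
Hence $\sum_jc_jB_j\preceq(1+\Lambda s^{-e/2})I$. Tensor with $B_i$ and sum over $i$. ∎

**Rings.** Fix an even integer $\ell\ge2$. Let $K=(K_{\mathbf i})_{\mathbf i\in[n]^a}$ be a family of vectors in a Euclidean space with orthonormal basis $(e_\alpha)$. Define
$$L(z)=\sum_{\mathbf i}\langle K_{\mathbf i},z\rangle B_{\mathbf i},$$
$$\operatorname{Ring}(K)=\sum_{\alpha_1,\dots,\alpha_\ell}\operatorname{Tr}\big(L(e_{\alpha_1})\cdots L(e_{\alpha_\ell})\big)\;e_{\alpha_1}\otimes\dots\otimes e_{\alpha_\ell}.$$

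**Lemma 6 (rings).** Let $R=\operatorname{Ring}(K)$ and $\Phi=\sum_{\mathbf i,\mathbf j}\langle K_{\mathbf i},K_{\mathbf j}\rangle B_{\mathbf i}\otimes B_{\mathbf j}$. For every $z$ and every unit $v\in\mathbb R^d$,
$$\langle R,z^{\otimes\ell}\rangle\ge\Big(\sum_{\mathbf i}\langle K_{\mathbf i},z\rangle\langle b_{\mathbf i},v^{\otimes a}\rangle^2\Big)^\ell,\qquad |R|\le d^a\|\Phi\|^{\ell/2}.$$

*Proof.* The matrix $L(z)$ is symmetric and $\ell$ is even. Therefore
$$\langle R,z^{\otimes\ell}\rangle=\operatorname{Tr}L(z)^\ell\ge\|L(z)\|^\ell\ge\langle v^{\otimes a},L(z)v^{\otimes a}\rangle^\ell.$$
For the second claim, note that $\Phi=\sum_\alpha L(e_\alpha)\otimes L(e_\alpha)$. Since $(\operatorname{Tr}X)^2=\operatorname{Tr}(X\otimes X)$, we get $|R|^2=\operatorname{Tr}\Phi^\ell\le d^{2a}\|\Phi\|^\ell$. ∎

## 3. Amplification

### 3.1 The construction

The construction uses only the rows, $s$ and $\ell$.

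**Splitting one mode.** Given a tensor $\varphi$ and a mode, let $T$ index the $s$ largest values of $|\varphi[b_i]|$, breaking ties by index. Define the *light children* $\varphi_1,\dots,\varphi_n$ and the *heavy child* $\varphi_*$ by
$$\varphi_i=\begin{cases}\varphi[b_i],&i\notin T,\\0,&i\in T,\end{cases}\qquad\qquad \varphi_*=\sum_{i\in T}b_i^{\otimes3}\otimes\varphi[b_i].$$
In the heavy child, three new modes replace the specified one. Call the second and third of them *auxiliary*.

**Splitting all modes.** Let $\psi$ have order $m$, let $J\subseteq[m]$, and put $a=m-|J|$. Starting from $\psi$, process its original modes $p=1,\dots,m$ in order. If $p\in J$, pass to the heavy child. Otherwise, branch to all $n$ light children. The set $T$ is recomputed at every node.

The leaves are tensors $\psi^J_{\mathbf i}$ of order $3|J|$, indexed by $\mathbf i\in[n]^a$.

**Successors.** Form
$$R^J(\psi)=\operatorname{Ring}(K),\qquad K_{\mathbf i}=\psi^J_{\mathbf i}\otimes b_{\mathbf i}.$$
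This tensor has $\ell(m+2|J|)$ modes, of which $2\ell|J|$ are auxiliary. Contract the auxiliary modes one at a time with rows, in all possible ways. The resulting tensors, over all $J$, are the *successors* of $\psi$. Each has order $\ell m$.

**The family $\mathcal T$.** Start with the standard basis vectors of $\mathbb R^d$ and take successors for $\ell/2$ generations. Let $\mathcal T$ consist of:

- the rows $b_i$;
- every tensor met in this process, including the nodes of the splitting trees, the rings and their partial contractions;
- the tensor $R_0=\operatorname{Ring}\big((b_i\otimes b_i)_{i\in[n]}\big)$ and all its partial contractions with rows.

All orders are at most $3\ell^{\ell/2}$. Thus $\mathcal T$ and all its fibers can be listed in time $n^{2^{O(\ell\log\ell)}}$.

Multiplying all rows by a positive constant multiplies each tensor in $\mathcal T$ by a positive constant. The directions of the fibers therefore do not depend on the scale of $A$.

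### 3.2 The analysis

**Proposition 7.** Suppose that every tensor in $\mathcal T$ is flat. Put
$$\eta=d^{1/\ell},\qquad \sigma^2=\frac{\Lambda}{s}\Big(1+\frac{\Lambda}{\sqrt s}\Big).$$
Then both of the following hold.

(a) $\lambda^2\le2\eta^2k\sigma$ or $\lambda^3\le2\eta^2k\kappa$.

(b) $\lambda^3\le\eta k\kappa\sqrt{\Lambda(1+\Lambda/s)}$.

*Proof of (a).* Let $u$ be a unit top eigenvector of $\sum_i\langle b_i,w\rangle^2B_i$, with eigenvalue $\theta$. Put $g_i=\langle b_i,u\rangle\langle b_i,w\rangle^2$. By (1) and the eigenvector equation,
$$\theta\ge\lambda^2/k,\qquad \sum_ig_ib_i=\theta u.\tag{4}$$
For $\psi\neq0$ of order $m$, define $c(\psi)=\operatorname{corr}(\psi,u^{\otimes m})^{1/m}$. Also put
$$\gamma=\min\Big\{\frac{\theta}{2\sigma},\ \frac{\theta\lambda}{2\kappa}\Big\}.$$

**Claim.** If $\psi$ belongs to a generation before the last and $c(\psi)>0$, then some successor $\psi'$ satisfies $c(\psi')\ge(\gamma/\eta)\,c(\psi)$.

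*Step 1: splitting preserves the signal.* At every node, (4) gives the identity
$$\theta\,\varphi[u]=\sum_ig_i\,\varphi[b_i]=\sum_ig_i\varphi_i+\varphi_*[u,w,w],$$
where the last term contracts the three new modes. Apply this to each original mode in turn. With $g_{\mathbf i}=g_{i_1}\cdots g_{i_a}$ and $z_J=(u\otimes w\otimes w)^{\otimes|J|}$, we obtain
$$\theta^m\langle\psi,u^{\otimes m}\rangle=\sum_{J\subseteq[m]}\ \sum_{\mathbf i}g_{\mathbf i}\langle\psi^J_{\mathbf i},z_J\rangle.$$
Fix $J$ for which the inner sum has absolute value at least $(\theta c(\psi)/2)^m|\psi|$. Put $R=R^J(\psi)$ and $z=z_J\otimes u^{\otimes a}$. Then
$$\langle K_{\mathbf i},z\rangle\langle b_{\mathbf i},w^{\otimes a}\rangle^2=g_{\mathbf i}\langle\psi^J_{\mathbf i},z_J\rangle.$$
Lemma 6 with $v=w$ now gives
$$\langle R,z^{\otimes\ell}\rangle\ge\big((\theta c(\psi)/2)^m|\psi|\big)^\ell.\tag{5}$$

*Step 2: every leaf is small.* By (2) and the choice of $T$, each light child satisfies $|\varphi_i|^2\le|\varphi|^2/s$. For the heavy child, (3) and (2) give
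$$|\varphi_*|^2=\sum_{i,j\in T}A_{ij}^3\langle\varphi[b_i],\varphi[b_j]\rangle\le\sum_{i\in T}|\varphi[b_i]|^2\sum_{j\in T}|A_{ij}|^3\le|\varphi|^2.$$
Hence $|\psi^J_{\mathbf i}|^2\le s^{-a}|\psi|^2$ for every $\mathbf i$.

*Step 3: the ring is small.* By Step 2,
$$|\langle K_{\mathbf i},K_{\mathbf j}\rangle|\le s^{-a}|\psi|^2\prod_{p=1}^a|A_{i_pj_p}|.$$
Each $B_{\mathbf i}\otimes B_{\mathbf j}$ is positive semidefinite. After reordering tensor factors, it follows that
$$\pm\Phi\preceq s^{-a}|\psi|^2M_1^{\otimes a}.$$
Lemma 5 gives $\|\Phi\|\le\sigma^{2a}|\psi|^2$, and Lemma 6 gives
$$|R|\le d^m(\sigma^a|\psi|)^\ell.\tag{6}$$

*Step 4: removing the auxiliary modes.* In $z^{\otimes\ell}$, the auxiliary modes carry $w$ and all other modes carry $u$. Apply Lemma 4 to the $2\ell|J|$ auxiliary modes in turn. By (5) and (6), the resulting successor $\psi'$ satisfies
$$c(\psi')^{\ell m}\ge\Big(\frac\lambda\kappa\Big)^{\ell|J|}\operatorname{corr}(R,z^{\otimes\ell})\ge d^{-m}\,c(\psi)^{\ell m}\Big(\frac{\theta}{2\sigma}\Big)^{\ell a}\Big(\frac{\theta\lambda}{2\kappa}\Big)^{\ell|J|}.$$
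Since $a+|J|=m$, this proves the claim.

Some standard basis vector has $c\ge d^{-1/2}$. Applying the claim $\ell/2$ times yields
$$1\ge d^{-1/2}(\gamma/\eta)^{\ell/2}=\gamma^{\ell/2}/d.$$
Thus $\gamma\le\eta^2$. Together with $\theta\ge\lambda^2/k$, this proves (a).

*Proof of (b).* For $R_0$, the operator $\Phi$ is $M_2$. By (1) and Lemmas 5 and 6,
$$\langle R_0,w^{\otimes2\ell}\rangle\ge(\lambda^2/k)^\ell,\qquad |R_0|\le d\,\big(\Lambda(1+\Lambda/s)\big)^{\ell/2}.$$
Applying Lemma 4 to all $2\ell$ modes gives $1\ge(\lambda/\kappa)^\ell\operatorname{corr}(R_0,w^{\otimes2\ell})$. Taking $\ell$-th roots proves (b). ∎

## 4. Proof of Theorem 1

Take $s=k$ and an even $\ell\ge1/\varepsilon$, so that $\eta\le n^\varepsilon$. List all nonzero fibers of tensors in $\mathcal T$, together with a top eigenvector of $\sum_iB_i$. Return the solution given by the listed vector that maximizes $\mathrm{val}_k(v)/|v|^2$.

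For the analysis, scale $A$ so that this maximum is $1$. Every listed vector is then flat, and the approximation ratio is at most $\lambda$.

The two bounds of [1] follow at once. Flatness of the top eigenvector gives $\lambda\le\Lambda\le n/k$. By (3), $\lambda^2\le\sum_{i,j\in S}A_{ij}^2\le k$.

Since $\Lambda\le n/k$, we have $k\sigma\le\sqrt n+nk^{-3/4}$. The first alternative in Proposition 7(a) therefore gives
$$\lambda\le\sqrt2\,\eta\,\big(n^{1/4}+n^{1/2}k^{-3/8}\big).$$
The second alternative gives $\lambda^4\le\lambda^3n/k\le2\eta^2n$, which implies the same bound.

If $k\ge\sqrt n$, then $\Lambda\le k$, and Proposition 7(b) gives $\lambda^3\le\eta\sqrt{2nk}$. If $k<\sqrt n$, then $\lambda\le\sqrt k\le(nk)^{1/6}$. This proves all four bounds.

Finally, $(nk)^{1/6}\le n^{7/26}$ for $k\le n^{8/13}$, and $n^{1/2}k^{-3/8}\le n^{7/26}$ for $k\ge n^{8/13}$. For $k\ge n^{2/3}$, we have $n^{1/2}k^{-3/8}\le n^{1/4}$. ∎

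## 5. Proof of Theorem 2

For a subspace $U$ of dimension at most $r$, define its *score* as the sum of the $k$ largest numbers $|\Pi_Ub_i|^2$, where $\Pi_U$ is the orthogonal projection. By Ky Fan's principle, $\mathrm{OPT}_{k,r}$ is the maximum score. Every such subspace yields a feasible solution of value at least its score.

We describe a procedure that, given $L>0$, either finds a score greater than $rL$ or establishes that
$$\mathrm{OPT}_{k,r}=O(n^{7/23+\varepsilon}\,rL).$$
This suffices. The span of the longest row has score at least $\operatorname{Tr}A/n$. Run the procedure for $L=2^{-j}\operatorname{Tr}A$ with $0\le j\le\lceil\log_2(nr)\rceil$, and let $Z$ be the best score found, including that of the longest row. One of these values satisfies $Z\le rL\le2Z$, and its run establishes the ratio.

Scale so that $L=1$. Put $s=\lfloor k/r\rfloor\ge k/(2r)$, so that $\kappa\le2r$, and take $\ell$ as in Section 4. Assume from now on that every tested subspace has score at most $r$.

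### Deflation

Test a top-$r$ eigenspace $U_0$ of $\sum_iB_i$. Its score is at least $k/n$ times the sum of the top $r$ eigenvalues. After projecting the rows onto $U_0^\perp$, we therefore have $\Lambda\le n/k$. Further projections preserve this bound.

Build $\mathcal T$ for the current rows. If some fiber is not flat, project it onto the current subspace and normalize it. This gives a unit vector $v$ with $\mathrm{val}_s(v)>1$, for both the current and the original rows. Project the rows onto $v^\perp$ and repeat.

The vectors found are orthonormal. If there were $r$ of them, their span would have score greater than $r$, because $rs\le k$. So the process stops with fewer than $r$ vectors. Test their span $U_1$ as well.

Let $r\bar\lambda$ be the optimum for the final rows. The parts removed in $U_0$ and $U_1$ have total squared length at most $2r$ on any $k$ rows. Using $|x+y|^2\le2|x|^2+2|y|^2$, we get
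$$\mathrm{OPT}_{k,r}\le2r\bar\lambda+4r.$$

From now on, $b_i$ and $A$ refer to the final rows, for which $\mathcal T$ is flat. We may assume $\bar\lambda\ge2$. Since $\bar\lambda\le\lambda\le\Lambda\le n/k$, Proposition 7(a) gives
$$\bar\lambda\le\frac nk,\qquad \bar\lambda=O(n^\varepsilon)\max\big\{(nr)^{1/4},\ n^{1/2}(k/r)^{-3/8},\ (kr)^{1/3}\big\}.\tag{7}$$

### Neighborhoods

For each $j$, there are at most $n$ nonempty sets of the form $N=\{i:A_{ij}^2\ge\tau\}$. For each one, test a top-$r$ eigenspace of $\sum_{i\in N}B_i$, omitting zero eigenvalues. This subspace is orthogonal to $U_0$ and $U_1$, so it has the same score for the original rows. Since its score is at most $r$, every projection $\Pi$ of rank at most $r$ satisfies
$$\sum_{i\in N}|\Pi b_i|^2\le r\max\{1,|N|/k\}.\tag{8}$$
We claim that
$$\bar\lambda=O(\log n)\max\big\{(k/r)^{1/2},\ k^{1/3},\ (nk/r)^{1/5}\big\}.\tag{9}$$

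Take an optimal support and projection $\Pi$. The values $|\Pi b_i|^2$ on the support are at most $1$ and sum to $r\bar\lambda$. Discard those below $1/k$ and group the rest dyadically. We obtain a set $S'$ of size $h\le k$ and a number $p$ such that $|\Pi b_i|^2\ge p$ on $S'$ and
$$\mu:=hp/r=\Omega(\bar\lambda/\log n).$$
By Cauchy–Schwarz,
$$\sum_{i,j\in S'}A_{ij}^2=\Big\|\sum_{i\in S'}B_i\Big\|_F^2\ge\frac{(hp)^2}{r}=r\mu^2.$$

If $r\mu^2<4k$, then (9) holds. Otherwise, put $\tau=r\mu^2/(4h^2)$. Terms below $\tau$ contribute at most $r\mu^2/4$ to the last sum. By (3), terms above $1/s$ contribute at most $1$ per row, hence at most $k\le r\mu^2/4$ in total. So at least $sr\mu^2/2$ pairs in $S'\times S'$ satisfy $A_{ij}^2\ge\tau$.

For some $j\in S'$, the set $N=\{i:A_{ij}^2\ge\tau\}$ therefore contains at least $sr\mu^2/(2h)$ elements of $S'$. Thus
$$\sum_{i\in N}|\Pi b_i|^2\ge\frac{sr^2\mu^3}{2h^2}\ge\frac{r\mu^3}{4k}.$$
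Also $\sum_iA_{ij}^2\le\Lambda$, so $|N|/k\le\Lambda/(k\tau)\le4n/(r\mu^2)$. By (8), either $\mu^3\le4k$ or $\mu^5\le16nk/r$. This proves (9).

### Combining the bounds

- If $k\ge n^{16/23}$, then $\bar\lambda\le n/k\le n^{7/23}$.
- If $k<n^{16/23}$ and $k/r\le n^{12/23}$, the three terms in (9) are at most $n^{6/23}$, $n^{16/69}$ and $n^{7/23}$.
- Otherwise $r\le n^{4/23}$, and the three terms in the maximum in (7) are at most $n^{27/92}$, $n^{7/23}$ and $n^{20/69}$.

In every case, $\bar\lambda=O(n^{7/23+\varepsilon})$. ∎

## 6. Proof of Theorem 3

Now let $b_1,\dots,b_n\in\mathbb R^d$ be the rows of $X\ne0$. No splitting is needed. For $\psi$ of order $m$, its successor is $\operatorname{Ring}(K)$ with
$$K_{\mathbf i}=\langle\psi,b_{\mathbf i}\rangle\,b_{\mathbf i}^{\otimes(q-3)}.$$
It has order $\ell m(q-3)$. Start with the standard basis vectors and run $\ell/2$ generations.

At each step, consider three tensors:

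- $\psi$ itself;
- the identity matrix $E$ on $(\mathbb R^d)^{\otimes m}$, viewed as a tensor of order $2m$;
- a unit eigenvector $Y$ of $\Phi$ whose eigenvalue has the largest absolute value.

List all nonzero fibers of these tensors and of their partial contractions with rows. Output the listed $v$ that maximizes $\|Xv\|_q/|v|$. For the analysis, scale $X$ so that this maximum is $1$.

Let $\varphi$ be any of these tensors or partial contractions, and let $v$ range over its fibers in one mode. Minkowski's inequality gives
$$\Big(\sum_i|\varphi[b_i]|^q\Big)^{2/q}\le\sum_v\|Xv\|_q^2\le|\varphi|^2.$$
Induction on the order, which is the usual tensorization argument [8], gives
$$\sum_{\mathbf i}\langle\varphi,b_{\mathbf i}\rangle^q\le|\varphi|^q.\tag{10}$$
By Hölder's inequality with $q$ factors, and by (10) for $\psi$, $E$ and $Y$,
$$\|\Phi\|=\Big|\sum_{\mathbf i,\mathbf j}\big(\langle\psi,b_{\mathbf i}\rangle\langle\psi,b_{\mathbf j}\rangle\big)\,\langle E,b_{\mathbf i}\otimes b_{\mathbf j}\rangle^{q-3}\,\langle Y,b_{\mathbf i}\otimes b_{\mathbf j}\rangle^2\Big|\le|\psi|^2d^{m(q-3)/2}.$$

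Let $w$ now be a unit maximizer of $\|Xw\|_q^q$, with value $\theta$. The Lagrange condition is $\sum_i\langle b_i,w\rangle^{q-1}b_i=\theta w$. Lemma 6 shows that the successor $\psi'$ satisfies
$$\langle\psi',w^{\otimes\ell m(q-3)}\rangle\ge\big(\theta^m\langle\psi,w^{\otimes m}\rangle\big)^\ell,\qquad |\psi'|\le d^m\big(|\psi|\,d^{m(q-3)/4}\big)^\ell.$$
Define $c(\cdot)$ as before, with $w$ in place of $u$. Since $c(\psi')\le1$,
$$c(\psi')\ge c(\psi')^{q-3}\ge\theta\,d^{-(q-3)/4-1/\ell}\,c(\psi).$$
Starting from $c\ge d^{-1/2}$ and iterating $\ell/2$ times gives $\theta\le d^{(q-3)/4+2/\ell}$. Take $q$-th roots and $\ell\ge1/\varepsilon$. ∎

## 7. The low-degree lower bound

This section justifies the last column of the table. It follows the standard calculation for non-Gaussian component analysis, as in Mao and Wein [9].

**Proposition 8.** Let $\beta=n^{-\varepsilon}\min\{\sqrt k,n^{1/4},n/k\}$, and assume $\beta\ge1$. There are distributions $P$ and $Q$ on rows $b_1,\dots,b_n\in\mathbb R^k$ with these properties.

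1. With probability $1-o(1)$, $\mathrm{OPT}_{k,1}=O(k\log n)$ under $Q$, and $\mathrm{OPT}_{k,1}=\Omega(k\beta)$ under $P$.
2. Every polynomial $f$ of degree at most $D=n^\varepsilon$ in the rows satisfies $|\mathbb E_Pf-\mathbb E_Qf|\le o(1)\sqrt{\operatorname{Var}_Qf}$.

*Proof.* Under $Q$, the rows are independent standard Gaussians. Under $P$, draw a uniform unit vector $u$ and independently replace each row's component along $u$ by a sample from
$$\nu=\rho\,N(0,1+\beta)+(1-\rho)\,N\Big(0,\,1-\frac{\rho\beta}{1-\rho}\Big),\qquad \rho=k/n.$$
This is well defined for large $n$, since $\rho\le\rho\beta\le n^{-\varepsilon}$.

Under $Q$, property 1 follows from the Gaussian operator-norm tail bound and a union bound over supports. Under $P$, with high probability at least $k/2$ rows use the first mixture component, and $\mathrm{val}_k(u)=\Omega(k\beta)$.

Let $\hat\nu(j)$ be the mean under $\nu$ of the $j$-th normalized Hermite polynomial, and let $u'$ be an independent copy of $u$. Hermite expansion gives [9]
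$$\sup_{\deg f\le D}\frac{(\mathbb E_Pf)^2}{\mathbb E_Qf^2}=\sum_{\alpha\in\mathbb N^n,\ \sum_i\alpha_i\le D}\mathbb E\langle u,u'\rangle^{\sum_i\alpha_i}\prod_i\hat\nu(\alpha_i)^2.$$
The odd coefficients vanish by symmetry, and $\hat\nu(2)=0$ because $\nu$ has variance $1$. The coefficient of order $2j$ for $N(0,1+t)$ has absolute value at most $|t|^j$. Hence $|\hat\nu(2j)|\le2\rho\beta^j$ for $j\ge2$ and large $n$. Also $\mathbb E\langle u,u'\rangle^{2t}\le(D/k)^t$ for $2t\le D$.

Since $\beta^2D/k\le n^{-\varepsilon}$, the supremum is at most
$$\Big(1+4\rho^2\sum_{j\ge2}(\beta^2D/k)^j\Big)^n\le\exp(8\beta^4D^2/n)=1+o(1).$$
The constant polynomial contributes $1$ to the expansion. The nonconstant part is therefore $o(1)$, which is property 2. ∎
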